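\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\Ham}{\operatorname{Ham}}
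\newcommand{\id}{\operatorname{id}}
\newcommand{\ev}{\operatorname{ev}}

\title[Formality for the Hamiltonian group]{Equivariant formality for the full Hamiltonian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the rational Leray spectral sequence of a Hamiltonian fibration with closed fiber degenerates over an arbitrary base. This settles the c-splitting conjecture of Lalonde and McDuff, and extends equivariant formality from compact Lie groups to the whole group of Hamiltonian diffeomorphisms. Over a finite complex $B$, the splitting holds in every complex-oriented cohomology theory once we invert the torsion primes of $H_2(B;\Z)$ and an integer depending only on $\dim B$. The proof combines genus zero Gromov--Witten theory with Goodwillie's theorem on the equivariant homology of free loop spaces.
\end{abstract}

\maketitle

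\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2m>0$, and let a connected group $G$ act on it by Hamiltonian diffeomorphisms. Following \cite{GKM}, the action is called equivariantly formal if the Leray spectral sequence of the Borel fibration $M\to M_G\to BG$ degenerates. For compact Lie groups and rational coefficients, this always happens, by Atiyah--Bott \cite{AtB} and Kirwan \cite{Kir}. Bai and Pomerleano \cite[Theorem 1.2]{BP} extended the result to all complex-oriented cohomology theories when $G$ is a product of unitary groups. Pomerleano and Teleman \cite[Theorem 1.4]{PT} then proved a statement about $MU$-modules which gives the following.

\begin{thm}[\cite{BP,PT}]\label{thm:known}
Let $G$ be a compact connected Lie group, and let $\E^*$ be a complex-oriented theory in which the torsion primes of $BG$ are invertible. Then $\E^*(M_G)\cong\E^*(BG\times M)$.
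\end{thm}

It is natural to ask whether $G$ has to be compact, or even finite-dimensional. The universal case is $G=\Ham(M,\omega)$. It amounts to studying all \emph{Hamiltonian fibrations}, that is, bundles $M\to P\to B$ with structure group $\Ham(M,\omega)$. Lalonde and McDuff \cite{LM} asked whether the rational cohomology of every such bundle splits additively. The affirmative answer is known as the \emph{c-splitting conjecture} (see \cite{Hal,Ked}). Our main result proves this conjecture, together with a complex-oriented refinement. For a finite complex $B$, let $\tau(B)$ be the order of the torsion subgroup of $H_2(B;\Z)$.

\begin{thm}\label{thm:main}
There are positive integers $c_3,c_4,\dots$ with the following property. Let $M\to P\to B$ be a Hamiltonian fibration over a connected CW complex, and let $\E^*$ be a complex-oriented cohomology theory. Assume one of the following:
\begin{enumerate}
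\item the coefficient ring $\E_*$ is a $\Q$-algebra;
\item $B$ is finite of dimension at most $d$, where $d\geq3$, and $c_d\,\tau(B)$ is invertible in $\E_*$;
\item $B$ is finite, and $H_*(B;\Z)$ and $H_*(M;\Z)$ are torsion-free.
\end{enumerate}
Then the Leray spectral sequence
\begin{equation}\label{eq:leray}
H^p(B;\E^q(M))\Longrightarrow \E^{p+q}(P)
\end{equation}
degenerates at $E_2$, and there is an isomorphism of $\E^*(B)$-modules $\E^*(P)\cong\E^*(B\times M)$.
\end{thm}

For group actions and ordinary cohomology, this takes the following form.

\begin{thm}\label{thm:equivariant}
Let $G$ be a path-connected topological group with a continuous homomorphism to $\Ham(M,\omega)$, for example $\Ham(M,\omega)$ itself. Let $\mathbf{k}$ be a field. Assume that either
\begin{enumerate}
\item $\mathbf{k}$ has characteristic zero, or
\item $\mathbf{k}$ has characteristic $p\nmid c_{2m+1}$, and $\pi_1(G)$ has no element of order $p$.
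\end{enumerate}
Then $M$ is equivariantly formal over $\mathbf{k}$, and $H^*_G(M;\mathbf{k})\cong H^*(BG;\mathbf{k})\otimes_{\mathbf{k}} H^*(M;\mathbf{k})$ as $H^*(BG;\mathbf{k})$-modules.
\end{thm}

\begin{rem}
To our knowledge, all earlier results restrict the structure group, the fiber or the base. Rational splitting was known for hard Lefschetz fibers \cite{Bla} and some others \cite{Hal,Ked}. It was also known over $S^2$ \cite{LMP,McD}, over spheres, coadjoint orbits and products of projective spaces \cite{LM}, and over certain rationally connected bases \cite{Hyv,BPX}. The results of \cite{BPX} include positive characteristic. Complex-oriented splitting was known over $S^2$ \cite{AMS}, with a family version in \cite{AbB}, and over products of Grassmannians \cite{BP}.
\end{rem}

\begin{rem}
The torsion hypothesis in Theorem \ref{thm:main} (2) is sharp. If $p\mid\tau(B)$, there is a torsion class $\alpha\in H^3(B;\Z)$ which is nonzero mod $p$. By a theorem of Serre \cite[Th\'eor\`eme 1.6]{Gro}, it is the Brauer class of a principal $PU(n)$-bundle. In the associated $\CP^{n-1}$-bundle, the hyperplane class transgresses to $\pm\alpha$. Thus, for $\dim B\le d$ and $p\nmid c_d$, \emph{the mod $p$ spectral sequence degenerates for all Hamiltonian fibrations over $B$ if and only if $H_2(B;\Z)$ has no $p$-torsion.}
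\end{rem}

\begin{rem}
Some small primes must be excluded even when $\tau(B)=1$, as the flag bundle over a large skeleton of $BG_2$ shows for $p=2$. Our constants $c_d$ are explicit but very large, and for compact groups Theorem \ref{thm:known} says more at the primes dividing them. We do not know whether the hypothesis on $H_*(M;\Z)$ can be dropped from Theorem \ref{thm:main} (3).
\end{rem}

\begin{example}
A smooth projective family with connected fibers over a simply connected smooth complex projective variety $B$ is a Hamiltonian fibration (see \cite[\S1.1]{BPX}). Its mod $p$ Leray spectral sequence therefore degenerates outside a finite set of primes which depends only on $\dim B$ and $\tau(B)$, and not on the family.
\end{example}

We deduce Theorem \ref{thm:main} from a splitting principle. The map $K\to B$ below plays the role that $BT\to BG$ plays for a compact group with maximal torus $T$.

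\begin{prop}\label{prop:principle}
Let $B$ be a simply connected finite complex of dimension at most $d$, where $d\ge3$, and let $R=\Z[1/(c_d\tau(B))]$. There are a connected finite complex $K$ and a map $g:K\to B$ such that:
\begin{enumerate}
\item $g_*:C_*(K;R)\to C_*(B;R)$ has a right inverse up to chain homotopy;
\item for every Hamiltonian fibration $P\to B$, the pullback $g^*P$ is $MU$-split in the sense of Definition \ref{defn:split}, with no primes inverted.
\end{enumerate}
\end{prop}

The complex $K$ parametrizes chains of two-spheres in $B$ which start at the base point, and $g$ records the other end. In Section \ref{sec:spheres}, holomorphic sections over these chains transport cohomology classes from one end to the other, which gives (2). To prove (1), in Section \ref{sec:loops} we let the chains end in a disc. The resulting space fibers over the homotopy quotient of the free loop space of $B$ by rotation. Goodwillie \cite{Goo} showed that this quotient has the rational cohomology of $BS^1$ once the equivariant parameter is inverted. We use this to show that there are enough chains.

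\begin{rem}
The use of holomorphic sections over a sphere as a correspondence between fibers is due to Seidel \cite{Sei} and Lalonde--McDuff--Polterovich \cite{LMP}. Comparing it with a trivial fibration through a nodal degeneration is the method of \cite{AMS}. Our fibration over the loop space is a topological substitute for a family of Floer complexes as in \cite{Hut,Sav}, although no Floer theory is used.
\end{rem}

\section{Splitting over families of spheres}\label{sec:spheres}

\subsection{Splittings}

A complex-oriented theory $\E^*$ comes with a multiplicative transformation $MU^*\to\E^*$. For a subring $R\subset\Q$, write $MU_R$ for the localization of $MU$. Let $\delta\in\E^{2m}(M\times M)$ be the Poincar\'e dual of the diagonal.

\begin{defn}\label{defn:split}
A Hamiltonian fibration $M\to P\xrightarrow{\pi}B$ over a connected CW complex is \emph{$\E$-split} if $\delta$ is the restriction of a class $\Gamma\in\E^{2m}(P\times M)$.
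\end{defn}

Since $B$ and $\Ham(M,\omega)$ are connected, the choice of fiber does not matter. The property is preserved by pullback. An $MU_R$-split fibration is $\E$-split whenever $\E_*$ is an $R$-algebra.

\begin{lemma}\label{lem:LH}
Suppose that $P$ is $\E$-split, and let $Z$ be a finite complex. There is an $\E^*(B)$-linear isomorphism $\E^*(B\times Z\times M)\cong\E^*(P\times Z)$, and the Leray spectral sequences of these two fibrations over $B$ are isomorphic.
\end{lemma}

\begin{proof}
Use the slant product with the fundamental class of $M$ to set
\[
\Phi(a)=\big((\pi\times\id)^*a\cup\Gamma\big)/[M].
\]
This map is $\E^*(B)$-linear. It is defined over any CW pair mapping to $B$, and it commutes with pullbacks and connecting maps. Over a point it is the identity. Induction over cells and the Milnor sequence show that it is always an isomorphism. Applying it to pairs of skeleta identifies the spectral sequences.
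\end{proof}

\begin{lemma}\label{lem:AH}
If the homotopy groups of a spectrum are $\Z[1/d!]$-modules, then $d_r=0$ for $2\le r\le d$ in its Atiyah--Hirzebruch spectral sequence for any CW complex.
\end{lemma}

\begin{proof}
Each $d_r$ is determined by a Postnikov section with $r$ consecutive homotopy groups. The stable stems in degrees $0<i<d$ vanish after inverting $d!$. Such a section is therefore a module over $H\Z[1/d!]$, and hence a product of Eilenberg--MacLane spectra.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $g:K\to B$ be a map of connected finite complexes with $\dim B\le d$, and let $R\subset\Q$ be a subring containing $1/d!$. Suppose that $C_*(K;R)\to C_*(B;R)$ has a right homotopy inverse. If $g^*P$ is $MU_R$-split, then so is $P$.
\end{lemma}

\begin{proof}
Compare the $MU_R$-spectral sequences of $P\times M\to B$ and $g^*P\times M\to K$. The map between them is injective on $E_2$. In the second, $d_2,\dots,d_d$ vanish by Lemmas \ref{lem:LH} and \ref{lem:AH}. By induction they vanish in the first, which then degenerates because $\dim B\le d$. In particular $\delta$ extends.
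\end{proof}

\subsection{Virtual classes}

Let $(N,\omega_N)$ be a closed symplectic manifold with a tame almost complex structure $J$. Let $\Mbar$ be the space of genus zero stable maps to $N$ with two marked points in a fixed homology class, and let $v$ be its virtual dimension. Call a point of $\Mbar$ \emph{good} if it has smooth domain, no automorphisms, and surjective linearized operator. We quote two results.
\begin{itemize}
\item By \cite{AMS,AMS2,HS}, $\Mbar$ is the zero set of a section $s$ of a vector bundle $\mathcal{E}$ over an orbifold $\mathcal{T}$. The triple is a stably complex derived orbifold of dimension $v$. Near a good point, $\mathcal{T}$ is a manifold and $s$ is a topological submersion.
\item By Abouzaid--Bai \cite[\S1.3]{AbB}, there is a natural transformation of homology theories on spaces from stably complex derived orbifold bordism to $MU_*$, which is the identity on classes of manifolds.
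\end{itemize}
We use them only through the following consequence.

\begin{lemma}\label{lem:vfc}
To each continuous map $h:\Mbar\to Z$ to a finite complex one can assign a class $[h]\in MU_v(Z)$ so that:
\begin{enumerate}
\item $[h'\circ h]=h'_*[h]$ for every map $h':Z\to Z'$;
\item if $h:\Mbar\to S^v$ collapses the complement of a small coordinate ball about a good point, then $[h]$ projects to a generator of $\widetilde{MU}_v(S^v)=\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $Z$ is an absolute neighborhood retract, $h$ extends to a neighborhood of $s^{-1}(0)$, uniquely up to shrinking and homotopy. This gives a derived orbifold bordism class of $Z$. Let $[h]$ be its image in $MU_v(Z)$. Naturality gives (1). In (2), excision shows that the reduced class depends only on the part of $\mathcal{T}$ near the ball. There we can perturb $s$ to a smooth transverse section. Its zero set is a manifold which maps with degree $\pm1$ to the ball, relative to the boundary.
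\end{proof}

\begin{rem}\label{rem:rational}
For rational homology in place of $MU_*$, Lemma \ref{lem:vfc} follows directly by capping the Thom class of $\mathcal{E}$ with the fundamental class of $\mathcal{T}$. All arguments below work in that setting. Thus parts (1) and (3) of Theorem \ref{thm:main}, and in particular the c-splitting conjecture, do not depend on \cite{AbB}.
\end{rem}

Our curves will lie in an open symplectic manifold. The next lemma, a variant of the embedding theorem of Gromov and Tischler (see \cite{Tis}), lets us apply Lemma \ref{lem:vfc} to them.

\begin{lemma}\label{lem:close}
Let $Q'$ be a relatively compact open subset of a symplectic manifold $(Q,\omega_Q)$. For some $r$ and some open ball $D\subset\CC^r$, the product $Q'\times D$ is symplectomorphic to an open subset of a closed symplectic manifold.
\end{lemma}

\begin{proof}
Choose a compact codimension zero submanifold $Q_1\subset Q$ whose interior contains $\overline{Q'}$, and a compatible complex structure on $TQ_1$. Choose an embedding $g_0$ of $Q_1$ in a large complex Grassmannian $\mathrm{Gr}$ which pulls the tautological bundle $\eta$ back to $TQ_1$. Since $H^2(Q_1;\mathbb{R})$ is spanned by integral classes, we can write
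\[
\omega_Q=g_0^*\omega_{\mathrm{Gr}}+\sum_i\lambda_i\,g_i^*\omega_{FS}+\sum_{j=1}^l da_j\wedge db_j
\]
on $Q_1$, with finitely many maps $g_i:Q_1\to\CP^n$, nonzero reals $\lambda_i$, and functions $a_j,b_j$. Together these maps embed $Q_1$ symplectically in
\[
N_0=\mathrm{Gr}\times\prod_i\CP^n\times\mathbb{R}^{2l}/\Z^{2l}
\]
with the corresponding product form $\omega_0$.

Choose a Hermitian bundle $\xi\to N_0$ with $TN_0\oplus\xi\cong\eta\oplus\CC^r$ and $r>\dim Q$. Let $N=\mathbb{P}(\xi\oplus\CC)$. A unitary connection on $\xi$ gives a curvature form for $\mathcal{O}(1)$ which is positive on the fibers and vanishes on the section $N_0=\mathbb{P}(\CC)$. Adding a small multiple of it to $\omega_0$ makes $N$ symplectic, and $N_0$ has symplectic normal bundle $\xi$. Thus $TN|_{Q_1}\cong TQ_1\oplus\CC^r$. The normal bundle of $Q_1$ in $N$ is stably trivial of rank $r>\dim Q$, hence trivial. Now apply the symplectic neighborhood theorem.
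\end{proof}

\subsection{Chains of spheres}

Let $B$ be a simply connected finite simplicial complex with base vertex $b_0$. Let $\bP=\CP^\infty$ be the space of lines $\ell\subset\CC^\infty$, with base point $\ell_*$. Write $S(\ell)$ for the unit circle in $\ell$. The homotopy quotient of the free loop space $LB$ by rotation is
\[
\cL=\{(\ell,\gamma)\mid \ell\in\bP,\ \gamma:S(\ell)\to B\}.
\]
The constant loops form a subspace $B\times\bP$. We regard $B=B\times\{\ell_*\}$ and $\bP=\{b_0\}\times\bP$ as subspaces of $\cL$.

\begin{defn}\label{defn:chain}
A \emph{chain of length $k$} consists of lines $\ell_0,\dots,\ell_k\in\bP$, linear maps $t_i:\ell_{i-1}\to\ell_i$ of norm $|t_i|\le\frac12$ for $1\le i\le k$, and continuous maps $f_i:S(\ell_i)\times[0,1]\to B$ for $0\le i\le k$. We require that $f_0(\cdot,0)=b_0$ and that
\begin{equation}\label{eq:match}
f_{i-1}(\zeta,1)=f_i(\zeta',0)\qquad\text{whenever } t_i\zeta=|t_i|\,\zeta'.
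\end{equation}
Let $\cD_k$ be the space of chains, with the compact-open topology on the $f_i$.
\end{defn}

Consecutive cylinders are glued along a circle if $t_i\neq0$. If $t_i=0$, condition \eqref{eq:match} makes both loops constant, and the cylinders meet at a node.

The map $e:\cD_k\to\cL$ which sends a chain to $(\ell_k,f_k(\cdot,1))$ is a Serre fibration. Indeed, to lift a homotopy, identify the moving lines unitarily, append the homotopy of loops to $f_k$, and rescale the interval. Embed $\cD_k$ in $\cD_{k+1}$ over $\cL$ by setting
\[
\ell_{k+1}=\ell_k,\qquad t_{k+1}=\tfrac12\id,\qquad f_{k+1}(\zeta,s)=f_k(\zeta,1).
\]
These are closed embeddings. Hence every compact subset of the colimit $\cD$ lies in some $\cD_k$, and $e:\cD\to\cL$ is a Serre fibration.

Let $\cX\to B$ be the restriction of $\cD$ to $B\subset\cL$, and let $F$ be its fiber over $b_0$. Define $\cX_k$ and $F_k$ in the same way from $\cD_k$. Let $\cX^\circ\subset\cX$ be the path component of the constant chain of length $0$.

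\begin{prop}\label{prop:chains}
Let $K$ be a connected finite simplicial complex, and suppose that $g:K\to B$ lifts to $\cX^\circ$. Then $g^*P$ is $MU$-split for every Hamiltonian fibration $P\to B$.
\end{prop}

\begin{proof}
After attaching an arc to $K$, we may assume that a point $y_0\in K$ is sent to the constant chain. By compactness the lift lands in some $\cX_k$, and all the lines lie in some $\CC^{n+1}$.

\emph{Step 1: a holomorphic family of curves.} Let $A$ be the complex manifold of tuples $(\ell_i,t_i)$ with $\ell_i\in\CP^n$ and $|t_i|<1$. Over $A$, consider the points $z_i=[x_i:w_i]\in\mathbb{P}(\ell_i\oplus\CC)=\ell_i\cup\{\infty\}$, for $0\le i\le k$, which satisfy
\[
w_{i-1}\,x_i=w_i\,t_i(x_{i-1}),\qquad 1\le i\le k.
\]
They form a proper family $\cC\to A$ of chains of rational curves, as in the expanded degenerations of \cite{Li}. It has disjoint sections $0=(0,\dots,0)$ and $\infty=(\infty,\dots,\infty)$. The projection is a submersion except at the nodes, where it has the local form $t_i=z_i\cdot z_{i-1}^{-1}$ in the coordinates $z_i$ and $z_{i-1}^{-1}$. Thus $A$ and $\cC$ are open subsets of smooth quasi-projective varieties, and so they are K\"ahler.

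Put $t_0=t_{k+1}=0$. Map $S(\ell_i)\times[0,1]$ onto the region
\[
|t_i|^{1/2}\le|z_i|\le|t_{i+1}|^{-1/2}
\]
of the component on which $z_i$ is a coordinate, by $z_i=\zeta\tan\theta$, with $\theta$ an increasing affine function of $s$. This is continuous in the parameters, because on this region $|z_j|\le|t_{i+1}|^{1/2}$ for $j>i$ and $|z_j|^{-1}\le|t_i|^{1/2}$ for $j<i$. The regions cover the curve. The only identifications are those of \eqref{eq:match} and the collapse of the first and last circles to $0$ and $\infty$. The $f_i$ therefore descend to a continuous map $f$ from $K\times_A\cC$ to $B$. It equals $b_0$ along $0$ and on the smooth fiber over $y_0$, and it equals $g$ along $\infty$.

Using an embedding $K\subset\CC^{n'}$, regard $K$ as a subset of $A\times\CC^{n'}$. For an open neighborhood $Y$ of $K$, let $X\to Y$ be the pullback of $\cC$. Since $B$ is an absolute neighborhood retract and $X\to Y$ is proper, for small $Y$ we can extend $f$ to $X$, with $f=b_0$ along $0$. Set $Q=f^*P$.

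\emph{Step 2: a closed target.} Over a manifold, Hamiltonian fibrations and their trivializations may be taken smooth (see \cite[\S2]{LM}). For a small ball $U\subset Y$ about $y_0$, we have $X|_U\cong U\times\CP^1$ holomorphically, and $Q$ is trivial over $X|_U$. After shrinking $U$, choose a Hamiltonian connection on $Q\to X$ which is the product connection over $X|_U$. Its coupling form $\Omega$ is closed, restricts to $\omega$ on the fibers, and makes the horizontal and vertical spaces orthogonal \cite[Chapter 6]{MS}. Over $U$ it is the pullback of $\omega$.

Define $J$ on $Q$ as follows. On the horizontal spaces, lift the complex structure of $X$. On the vertical spaces, choose an $\omega$-compatible structure which is a fixed structure on $M$ over $U$. The projections $Q\to X\to Y$ are then holomorphic. After shrinking $Y$, the form $\Omega+\kappa\,\omega_X$ tames $J$ for large $\kappa$, where $\omega_X$ is a K\"ahler form on $X$.

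Shrink $Y$ again, and replace $Y,U,X,Q$ by their products with the ball $D$ of Lemma \ref{lem:close}. Then $Q$ is an open subset of a closed symplectic manifold $N$. After one more shrinking, $J$ extends to a tame almost complex structure on $N$.

\emph{Step 3: the moduli space.} Let $\beta\in H_2(Q;\Z)$ be the class of $\{y_0\}\times\CP^1\times\{pt\}$. Let $\Mbar$ be the moduli space for its image in $H_2(N;\Z)$. Let $\cM\subset\Mbar$ be the open set of stable maps which lie in $Q$ and represent $\beta$ there. A K\"ahler form on $Y$ vanishes on $\beta$, so each such map lies over a single point of $Y$. The resulting map $\cM\to Y$ is proper, since $\Mbar$ is compact and $Q\to Y$ is proper. Hence the evaluation map $\ev:\cM\to Q\times_YQ$ is proper.

The sets $X^\infty=\{|z_k|>1\}$ and $X^0=\{|z_0|<1\}$ are disjoint open disc bundles over $Y$. The open subset
\[
W=Q|_{X^\infty}\times_YQ|_{X^0}\subset Q\times_YQ
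\]
is therefore an almost complex manifold. Restricting to the two sections over $K$ gives an inclusion $g^*P\times M\subset W$.

Consider a stable map in $\ev^{-1}(W)$ lying over $y\in U$. It maps to $\CP^1\times M$ with the product almost complex structure. Its component in $M$ is constant because $\Omega(\beta)=0$. Its component in $\CP^1$ has degree one, as we see by integrating $\omega_X$. The two marked points have distinct images, so stability leaves no room for constant components. The map is thus an embedded sphere $\{y\}\times\CP^1\times\{x\}$. Its linearized operator is the standard one on the sum of $T\CP^1$ and a trivial bundle, so it is good. Consequently, over $U$, the map $\ev$ identifies $\ev^{-1}(W)$ with
\begin{equation}\label{eq:diag}
(X^\infty\times_YX^0)|_U\times\Delta_M\ \subset\ (X^\infty\times_YX^0)|_U\times M\times M=W|_U,
\end{equation}
where $\Delta_M$ is the diagonal. In particular $v=\dim W-2m$.

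\emph{Step 4: the class $\Gamma$.} Choose a compact codimension zero submanifold $W_1\subset W$ whose interior contains $g^*P\times M$. By properness, $\ev$ induces a continuous map $h:\Mbar\to W_1/\partial W_1$, which sends everything outside $\ev^{-1}(\operatorname{int}W_1)$ to the base point. Let $\Gamma\in MU^{2m}(W_1)$ be Poincar\'e dual to the image of $[h]$ in $MU_v(W_1,\partial W_1)$.

Take a closed ball $D'\subset(X^\infty\times_YX^0)|_U$ about the point $(\infty,0)$ over $y_0$, so small that $W_2=D'\times M\times M$ lies in the interior of $W_1$. By Lemma \ref{lem:vfc} (1), $\Gamma|_{W_2}$ is dual to the class of the further collapse $\Mbar\to W_2/\partial W_2$. By \eqref{eq:diag}, this map factors through $(D'\times\Delta_M)/(\partial D'\times\Delta_M)$. Hence the restriction of $\Gamma$ to the fiber $M\times M$ over $y_0$ is the pushforward along the diagonal of some $\epsilon\in MU^0(M)$. That is,
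\[
\Gamma|_{M\times M}=\delta\cup\operatorname{pr}_2^*\epsilon.
\]
By Lemma \ref{lem:vfc} (2), $\epsilon$ restricts to $\pm1$ at a point. Since $M$ is compact and connected, $\epsilon$ is a unit. The class $\Gamma|_{g^*P\times M}\cup\operatorname{pr}_2^*\epsilon^{-1}$ extends $\delta$.
\end{proof}

\begin{rem}
Proposition \ref{prop:chains} applies to the inclusion $(\CP^n)^r\subset(\CP^{n+1})^r$. Choose a base point off the hyperplane in each factor, and join it to a given point by $r$ projective lines, moving one coordinate at a time. To land in $\cX^\circ$, precede this chain by a fixed sphere of the opposite class, and end it with a constant sphere with line $\ell_*$. For tori, this recovers the integral splitting of \cite{BP} over the finite approximations to $BT$.
\end{rem}

\section{Localization on the free loop space}\label{sec:loops}

Until \S\ref{sec:proofs}, $B$ remains a simply connected finite simplicial complex. Let $u\in H^2(\bP;\Z)$ be the hyperplane class. For a space over $\bP$ and integers $i\ge j$ of the same parity, write $\sS:H_i\to H_j$ for the cap product with $u^{(i-j)/2}$.

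\subsection{Goodwillie's theorem}

We use two results of Goodwillie, valid over any commutative ring $\Bbbk$ (\cite[\S V.1, \S III.4]{Goo}; see also \cite[\S7.3, \S4.1]{Lod}).
\begin{itemize}
\item The group $H_*(\cL;\Bbbk)$ is naturally the cyclic homology of the chain algebra $C_*(\Omega B;\Bbbk)$ of the Moore loop space. Cap product with $u$ corresponds, up to sign, to Connes' periodicity operator.
\item A degree zero derivation of a chain algebra, commuting with the differential, acts by zero on the image of the periodicity operator.
\end{itemize}
The next lemma is his vanishing theorem, with the denominators recorded.

\begin{lemma}\label{lem:goodwillie}
If $V$ is a $\Z[1/j!]$-module, then $\sS:H_{3j}(\cL,\bP;V)\to H_j(\cL,\bP;V)$ is zero.
\end{lemma}

\begin{proof}
It suffices to treat coefficients in the square-zero extension $\Bbbk=\Z[1/j!]\oplus V$. By Adams--Hilton \cite{AH}, we may replace $C_*(\Omega B;\Bbbk)$ by a quasi-isomorphic tensor algebra on free generators of positive degree. Its differential does not decrease word length.

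Let $\mathcal{F}^i$ be the subcomplex of the cyclic complex spanned by expressions with at least $i$ letters. It is preserved by the periodicity operator and lies in degrees at least $i$. Also, $\mathcal{F}^1$ computes $H_*(\cL,\bP;\Bbbk)$. The quotient $\mathcal{F}^i/\mathcal{F}^{i+1}$ is the weight $i$ summand of the cyclic complex of the same tensor algebra, equipped with the linear part of the differential. Word length is a derivation of this chain algebra, and it acts on the summand by $i$. So the periodicity operator vanishes on $H_*(\mathcal{F}^i/\mathcal{F}^{i+1})$ for $1\le i\le j$. Its $j$-th power therefore maps $H_{3j}(\mathcal{F}^1)$ into the image of $H_j(\mathcal{F}^{j+1})=0$.
\end{proof}

The group $\Lambda=\pi_2(B)=\pi_1(\Omega B)=\pi_1(\cL)$ acts on the homology of $F$, so we need a version of this lemma for the universal cover $\widetilde{\cL}$. Let $\widetilde{\bP}\cong\Lambda\times\bP$ be the preimage of $\bP$ in $\widetilde{\cL}$, and set
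\[
\nu(j)=3^{(j+1)^2}j.
\]

\begin{lemma}\label{lem:cover}
Suppose that $\Lambda$ is free abelian and $V$ is a $\Z[1/\nu(j)!]$-module. Then the image of $\sS:H_{\nu(j)}(\widetilde{\cL};V)\to H_j(\widetilde{\cL};V)$ lies in the image of $H_j(\widetilde{\bP};V)$.
\end{lemma}

\begin{proof}
Let $I\subset\Z[\Lambda]$ be the augmentation ideal, and view $V_a=I^a\otimes_\Z V$ as a local system on $\cL$. The groups $I^a/I^{a+1}$ are free abelian with trivial action. So $V_0\supset V_1\supset\cdots$ is a filtration with constant quotients, and $H_*(\cL;V_0)=H_*(\widetilde{\cL};V)$. Put $b=(j+1)^2$. We first claim that
\begin{equation}\label{eq:AR}
H_j(\cL;V_b)\to H_j(\cL;V_0)\quad\text{is zero.}
\end{equation}

Let $T$ be the torus with fundamental group $\Lambda$. For a basis $\lambda_i$ of $\Lambda$, the ring $\Z[\Lambda]$ is a localization of the polynomial ring on the elements $\lambda_i-1$. Let $\mathfrak{m}$ be the ideal they generate in that polynomial ring. Then $H_*(T;I^a)$ is the Koszul homology of $\mathfrak{m}^a$. In internal degree $n$, the Koszul complex of $\mathfrak{m}^a$ is the part of the Koszul resolution of $\Z$ in homological degrees at most $n-a$. Hence $H_i(T;I^a)$ is free abelian and concentrated in internal degree $a+i$. It follows that $H_*(T;I^{a+1})\to H_*(T;I^a)$ is zero.

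Loop multiplication gives a weak equivalence $T\times\widetilde{\Omega B}\to\Omega B$, where $\widetilde{\Omega B}$ is the universal cover. By the K\"unneth formula, $H_*(\Omega B;V_{a+1})\to H_*(\Omega B;V_a)$ is zero. The map $V_{a+1}\to V_a$ therefore lowers the Serre filtration for $\Omega B\to LB\to B$. So $V_{a+j+1}\to V_a$ induces zero on $H_i(LB;-)$ for $i\le j$. The same argument for $LB\to\cL\to\bP$ proves \eqref{eq:AR}.

Next, $V_0/V_b$ has a filtration with $b$ constant quotients. Applying Lemma \ref{lem:goodwillie} to them in turn, and using the long exact sequences of coefficients, we find that
\[
\sS:H_{3^bj}(\cL,\bP;V_0/V_b)\to H_j(\cL,\bP;V_0/V_b)
\]
is zero. Let $x\in H_{\nu(j)}(\cL;V_0)$. Then the image of $\sS x$ in $H_j(\cL;V_0/V_b)$ comes from $H_j(\bP;\Z)\otimes V_0/V_b$. Lift such a preimage to $x'\in H_j(\bP;V_0)=H_j(\widetilde{\bP};V)$. The difference between $\sS x$ and the image of $x'$ comes from $H_j(\cL;V_b)$, so it vanishes by \eqref{eq:AR}.
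\end{proof}

\subsection{Homology of the space of chains}

Let $\cY_k\subset\cD_k$ be the preimage of $B\times\bP$, that is, the space of chains whose last loop is constant. Define
\[
\sigma_k:\cY_k\times\bP\to\cY_{k+1}
\]
as follows: $\sigma_k(c,\ell)$ is the chain $c$ followed by $\ell_{k+1}=\ell$, $t_{k+1}=0$ and the constant map $f_{k+1}$. This is a map over $B\times\bP$, if we send $(c,\ell)$ to the end point of $c$ and the line $\ell$. The next lemma is the reason for allowing nodes.

\begin{lemma}\label{lem:pinch}
The inclusion $\cY_k\to\cY_{k+1}$ is homotopic over $B\times\bP$ to the map $c\mapsto\sigma_k(c,\ell_k)$. The homology Serre spectral sequence of $\cD|_{\bP}\to\bP$ degenerates at $E^2$ for every coefficient group.
\end{lemma}

\begin{proof}
For the first statement, shrink $t_{k+1}$ from $\frac12\id$ to $0$. Condition \eqref{eq:match} persists because the loop is constant. It follows that $\cD_k|_{\bP}\to\cD_{k+1}|_{\bP}$ factors, up to homotopy over $\bP$, through the product fibration $(\cD_k|_{\bP})\times\bP\to\bP$. So its image on $E^2$ consists of permanent cycles. Now pass to the colimit over $k$.
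\end{proof}

Define even integers $n_r$, and the constants of Theorem \ref{thm:main}, by
\begin{equation}\label{eq:constants}
n_1=0,\qquad n_r=\nu(n_{r-1}+r)-r,\qquad c_d=(n_d+d)!.
\end{equation}
The sequence $n_r$ is increasing, and $d!$ divides $c_d$.

\begin{prop}\label{prop:injective}
Suppose that $\dim B\le d$ and that $\pi_2(B)$ is free abelian. For every $\Z[1/c_d]$-module $V$, the map $H_*(F;V)\to H_*(\cX;V)$ is injective.
\end{prop}

\begin{proof}
Consider the homology Serre spectral sequence of the pullback of $\cD$ to $\widetilde{\cL}$. It has constant coefficients:
\[
E^2_{p,q}=H_p(\widetilde{\cL};H_q(F;V)).
\]
Write $E^r=\mathsf{Z}^r/\mathsf{B}^r$, with $\mathsf{B}^r\subset\mathsf{Z}^r\subset E^2$. Cap product with $u$ acts on each page and commutes with the differentials. We claim that for $1\le r\le d$,
\begin{equation}\label{eq:claim}
\sS:\mathsf{B}^{r+1}_{n_r,*}\to E^2_{0,*}\quad\text{is zero.}
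\end{equation}
For $r=1$ this holds because $\mathsf{B}^2=0$. Let $r\ge2$ and $y\in\mathsf{B}^{r+1}_{n_r,*}$. In $E^r$ we have $[y]=d^r[x]$ for some $x\in\mathsf{Z}^r_{n_r+r,*}$. Set $j=n_{r-1}+r$, so that $n_r+r=\nu(j)$. By Lemma \ref{lem:cover}, the class $\sS x\in E^2_{j,*}$ comes from $\widetilde{\bP}$. Over each component of $\widetilde{\bP}$ the fibration is $\cD|_{\bP}$, so $\sS x$ is a permanent cycle by Lemma \ref{lem:pinch}. Hence the class $\sS y\in E^2_{n_{r-1},*}$ satisfies $[\sS y]=d^r[\sS x]=0$ in $E^r$. In other words it lies in $\mathsf{B}^r$, and \eqref{eq:claim} follows by induction.

Now suppose that $z\in H_q(F;V)$ vanishes in $\cX$. For large $k$, it is the image of a class $z_k\in H_q(F_k;V)$ which vanishes in $\cX_k$. Since $\dim B\le d$, the class $z_k$ lies in $\mathsf{B}^{d+1}_{0,q}$ for the fibration $\cX_k\to B$. Therefore $z_k\times[\CP^{n_d/2}]$ lies in $\mathsf{B}^{d+1}_{n_d,q}$ for the product fibration $\cX_k\times\bP\to B\times\bP$.

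The inclusion $B\times\bP\subset\cL$ lifts to $\widetilde{\cL}$. So $\sigma_k$ maps the spectral sequence of this product fibration to the one above. Let $y\in\mathsf{B}^{d+1}_{n_d,q}$ be the image of $z_k\times[\CP^{n_d/2}]$. On the fiber, $\sigma_k$ is homotopic to the inclusion by Lemma \ref{lem:pinch}. Thus $\sS y=z$ in $E^2_{0,q}=H_q(F;V)$, and \eqref{eq:claim} gives $z=0$.
\end{proof}

\begin{lemma}\label{lem:section}
Under the hypotheses of Proposition \ref{prop:injective}, let $R\subset\Q$ be a subring containing $1/c_d$. There are a connected finite simplicial complex $K$ and a map $K\to\cX^\circ$ such that $C_*(K;R)\to C_*(B;R)$ has a right homotopy inverse.
\end{lemma}

\begin{proof}
We construct a chain map $s$ from the simplicial chains of $B$ to the singular chains of $\cX^\circ$, with coefficients in $R$, such that $s(\alpha)$ lies over $\alpha$ for each simplex $\alpha$. As $B$ is simply connected, the fiber $F^\circ$ of $\cX^\circ\to B$ is path connected. So we can send vertices to points and edges to paths.

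Suppose that $s$ is defined in degrees less than $j$, where $j\ge2$. Put $H=H_{j-1}(F^\circ;R)$ and $H'=H_{j-1}(\cX^\circ;R)$. For every simplex $\alpha$, the group $H_{j-1}(\cX^\circ|_\alpha;R)$ is canonically $H$. The obstruction to extending $s$ is the cochain
\[
o\in C^j(B;R)\otimes H,\qquad o(\alpha)=[s(\partial\alpha)].
\]
Since $R$ is a principal ideal domain, the map from cycles to $H'$ extends to a homomorphism $\rho:C_{j-1}(\cX^\circ;R)\to H'$. The image of $o$ in $C^j(B;R)\otimes H'$ is the coboundary of $\rho\circ s$.

Let $V$ be the cokernel of the coboundary map $C^{j-1}(B;R)\to C^j(B;R)$. We have just seen that $o$ vanishes in $V\otimes H'$. The composite
\[
V\otimes H\to H_{j-1}(F^\circ;V)\to H_{j-1}(\cX^\circ;V)
\]
is injective, by the universal coefficient theorem and Proposition \ref{prop:injective}. It factors through $V\otimes H'$. So $o$ vanishes in $V\otimes H$, which means that it is the coboundary of an $H$-valued cochain $\xi$. For each $(j-1)$-simplex $\alpha$, subtract from $s(\alpha)$ a cycle over $\alpha$ representing $\xi(\alpha)$. This makes $o=0$, and $s$ extends to degree $j$.

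By the acyclic carrier theorem, $e_*\circ s$ is homotopic to the standard map from simplicial to singular chains of $B$. Only finitely many singular simplices occur in $s$. Together with their faces, they define a finite $\Delta$-complex mapping to $\cX^\circ$. Join its components by arcs and subdivide to obtain $K$.
\end{proof}

\subsection{Proof of Theorems}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:principle}]
Write $\pi_2(B)=H_2(B;\Z)=\Lambda\oplus\Theta$, with $\Lambda$ free and $\Theta$ of order $\tau(B)$. Let $B'$ be the homotopy fiber of the corresponding map $B\to K(\Theta,2)$. It is simply connected, it has $\pi_2(B')=\Lambda$, and it has a CW model of finite type. The map $B'\to B$ has homotopy fiber $K(\Theta,1)$, so it is a homotopy equivalence on cellular chains with coefficients in $R$. A homotopy inverse lands in the chains of the $d$-skeleton $B''$ of $B'$.

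Since $d\ge3$, the complex $B''$ is simply connected with $\pi_2(B'')=\Lambda$. Replace it by a homotopy equivalent finite simplicial complex of dimension at most $d$. Lemma \ref{lem:section}, applied to $B''$, gives a map $K\to B''$. Its composite with $B''\to B$ satisfies (1). It satisfies (2) by Proposition \ref{prop:chains}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Part (2).} The space $B\Ham(M,\omega)$ is simply connected. So $P$ extends over the complex $B^+$ obtained by attaching a cone on the $1$-skeleton $B^{(1)}$. This complex is simply connected and has dimension at most $d$. The exact sequence
\[
0\to H_2(B;\Z)\to H_2(B^+;\Z)\to H_1(B^{(1)};\Z)
\]
shows that $\tau(B^+)=\tau(B)$. By Proposition \ref{prop:principle} and Lemma \ref{lem:descent}, the extension is $MU_R$-split for $R=\Z[1/(c_d\tau(B))]$. Hence $P$ is $\E$-split. Lemma \ref{lem:LH} gives the isomorphism of modules. It also identifies \eqref{eq:leray} with the Atiyah--Hirzebruch spectral sequence of $B$ for the theory $\E^*(-\times M)$, which degenerates by Lemma \ref{lem:AH}.

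\emph{Part (1).} Apply Part (2) with rational cohomology to the connected finite subcomplexes of $B$, and pass to the colimit in homology. This shows that $H_*(M;\Q)\to H_*(P;\Q)$ is injective. The same then holds for $M\times M\to P\times M$. A rational spectrum is a product of Eilenberg--MacLane spectra, so $\E^*(P\times M)\to\E^*(M\times M)$ is onto. Thus $P$ is $\E$-split, and we conclude by Lemmas \ref{lem:LH} and \ref{lem:AH}.

\emph{Part (3).} The $MU$-spectral sequence of $P\times M\to B$ has a torsion-free $E_2$ page. By Part (1), applied to this fibration, it degenerates after tensoring with $\Q$. Hence it degenerates, and $P$ is $MU$-split. By Lemma \ref{lem:LH}, it remains to see that the Atiyah--Hirzebruch spectral sequence of $B$ for $\E^*(-\times M)$ degenerates. Its $E_2$ page is $H^*(B;\Z)\otimes\E^*(M)$. The classes of $\E^*(M)$ are permanent cycles. So are those of $H^*(B;\Z)$, which lift to $MU^*(B)$ because $B$ has torsion-free homology. Multiplicativity finishes the proof.
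\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equivariant}]
By the Leray--Hirsch theorem, it suffices to show that the map $H_*(M;\mathbf{k})\to H_*(M_G;\mathbf{k})$ is injective. Choose a CW model of the simply connected space $BG$ whose $1$-skeleton is a point. A class in the kernel has degree at most $2m$. It therefore already vanishes over a finite subcomplex $B$ of dimension at most $2m+1$, and this subcomplex is simply connected.

Attach finitely many $3$-cells to $B$ to kill the kernel of $\pi_2(B)\to\pi_2(BG)=\pi_1(G)$, and extend the map to $BG$ over them. Then $H_2(B;\Z)$ is a subgroup of $\pi_1(G)$, so $c_{2m+1}\tau(B)$ is invertible in $\mathbf{k}$. By Theorem \ref{thm:main} (2), the class is zero.
\end{proof}

\end{document}
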